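\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\bt{\mathbf{t}}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{The thickness of Littlewood--Paley sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer V.~Lebedev's question of how thick a Littlewood--Paley set can be. If a closed null set $E\subset[0,1]$ has the Littlewood--Paley property in $L^p$ for some $p\ne2$, then it is covered by $O(\exp(\log^\theta(1/\delta)))$ intervals of length $\delta$, for some $\theta<1$. Conversely, for every $\theta<1$ we construct a perfect set which needs that many intervals, and for which the Littlewood--Paley inequalities hold on $L^p(w)$ for all $1<p<\infty$ and $w\in A_p$. We also find how fast Littlewood--Paley constants can grow as $p\to1$, and how dense a Littlewood--Paley partition of the integers can be.
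\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $E\subset\R$ be a nonempty closed set of measure zero, and let $\cI_E$ be the family of components of $\R\setminus E$. For a bounded function $m$ let $T_m$ be the Fourier multiplier with symbol $m$. Put $S_I:=T_{\chi_I}$ and
$$S^Ef:=\Big(\sum_{I\in\cI_E}|S_If|^2\Big)^{1/2}.$$
Following \cite{SS}, $E$ has \emph{property $LP(p)$} if $\|S^Ef\|_p\simeq\|f\|_p$. It is a \emph{Littlewood--Paley set} if this holds for every $p\in(1,\infty)$. The classical example is $D:=\{0\}\cup\{\pm2^k:k\in\Z\}$.

We write $A_p$ for the Muckenhoupt class on $\R$ and $\|\cdot\|_{p,w}$ for the norm of $L^p(w)$. The space $V_s(E)$ consists of the bounded functions whose $s$-variations over the intervals of $\cI_E$ are uniformly bounded. Finally, $N(F,\delta)$ is the least number of intervals of length $\delta$ that cover $F$.

Our main result settles the problem studied by V.~Lebedev in \cite{Le}: how large can $N(E,\delta)$ be when $E$ has property $LP(p)$, or is a Littlewood--Paley set?

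\begin{thA}
$(i)$ Let $E$ have property $LP(p)$ for some $p\neq2$. Then there are $\theta\in(0,1)$ and $C>0$ such that, for every bounded interval $I$,
$$N(E\cap I,\delta)\le C\exp\big(\log^\theta(|I|/\delta)\big)\qquad(0<\delta\le|I|).$$

$(ii)$ For every $\theta\in(0,1)$ there is a perfect null set $E\subset[0,1]$ with the following properties.
\begin{itemize}
\item[(a)] $\|S^Ef\|_{p,w}\simeq\|f\|_{p,w}$ for every $p\in(1,\infty)$ and $w\in A_p$.
\item[(b)] If $s\in(1,2)$ and $m\in V_s(E)$, then $T_m$ is bounded on $L^p(w)$ for every $p>s$ and $w\in A_{p/s}$.
\item[(c)] $E$ carries a probability measure $\nu$ with $\nu(J)\le C\exp(-\log^\theta(1/|J|))$ for all intervals $J$ with $0<|J|\le1$. In particular,
$$N(E,\delta)\ge C^{-1}\exp\big(\log^\theta(1/\delta)\big)\qquad(0<\delta\le1).$$
\end{itemize}
\end{thA}

Thus, given $\Phi:(0,1)\to[3,\infty)$, a Littlewood--Paley set $E\subset[0,1]$ with $N(E,\delta)\ge\Phi(\delta)$ for all small $\delta$ exists if and only if
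$$\limsup_{\delta\to0}\frac{\log\log\Phi(\delta)}{\log\log(1/\delta)}<1.$$
The criterion is the same for property $LP(p)$ with any fixed $p\ne2$.

We now recall the earlier results. The best upper bound was the following.

\begin{theorem}[{\cite[Theorem 2]{Le}}]\label{Leb}
Let $1<p<2$ and let $E$ have property $LP(p)$. Then $N(E\cap I,\delta)\le C(|I|/\delta)^{2/p'}$ for $0<\delta\le|I|$.
\end{theorem}

So a bounded Littlewood--Paley set satisfies $N(E,\delta)=O(\delta^{-\eps})$ for every $\eps>0$. Lebedev asks whether these estimates are sharp. As a partial answer he draws the second statement below from a theorem of K.~Hare and I.~Klemes.

\begin{theorem}[{\cite{HK95}, \cite[Theorem 4]{Le}}]\label{HK}
A closed null set $E\subset[0,1]$ is a Littlewood--Paley set if its bounded complementary intervals can be enumerated so that $|I_{k+1}|/|I_k|\to0$. For every positive nondecreasing $\gamma$ with $\gamma(0+)=0$ there is such a set, which is perfect and satisfies $N(E,\delta)\ge c\gamma(\delta)\log(1/\delta)$ for small $\delta$.
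\end{theorem}

The iterated lacunary sets of P.~Sj\"ogren and P.~Sj\"olin \cite{SS} are countable, and their covering numbers reach any fixed power of $\log(1/\delta)$. To our knowledge no thicker example was known. See \cite{HK89,HK92} for the background, and \cite{Pre} for recent work on partitions with prescribed lengths.

On the weighted side, S.~Kr\'ol proved the following by means of estimates for the $\ell^{s'}$-versions of Rubio de Francia's square functions.

\begin{theorem}[{\cite[Theorem A$(i)$]{Kr}}]\label{Krol}
Let $s\in(1,2]$ and $m\in V_s(D)$. Then $T_m$ is bounded on $L^p(w)$ for every $p\ge s$ and $w\in A_{p/s}$.
\end{theorem}

The link with arithmetic is given by the $\Lambda(q)$ constants. Put $e(x):=e^{2\pi ix}$ and $\T:=\R/\Z$. For $X\subset\Z$ and $q\ge2$, let $\Lambda_q(X)$ be the best constant in
$$\Big\|\sum_{a\in X}c_ae(a\,\cdot)\Big\|_{L^q(\T)}\le\Lambda_q(X)\|c\|_{\ell^2}.$$
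We write $\fl{tE}:=\{\fl{t\xi}:\xi\in E\}$ and
$$K_q(E):=\sup_{k\in\Z}\Lambda_q(\fl{2^kE}).$$
This is the multiscale Zygmund constant of O.~Bakas, V.~Ciccone, F.~Di Plinio, M.~Fraccaroli, I.~Parissis and M.~Vitturi. One of their results is the following.

\begin{theorem}[{\cite[Theorem B]{Six}}]\label{Six}
Let $1<r\le2$. For every bounded, compactly supported $f$ there is a sparse family $\mathcal S$ of intervals such that, almost everywhere,
$$S^Ef\le CK_{r'}(E)\sum_{Q\in\mathcal S}\Big(\frac1{|Q|}\int_Q|f|^r\Big)^{1/r}\chi_Q .$$
\end{theorem}

Theorem A shows that neither Theorem \ref{Leb} nor the known examples give the true order. Its part $(ii)$ also extends Theorem \ref{Krol}, for $p>s$ and $s<2$, to these much thicker singular sets.

For the weighted estimates we use the scheme of \cite[Section 3]{Kr}, which goes back to \cite{RdF85}. One passes to a Whitney decomposition, forms a smooth square function $G$, and bounds the sharp maximal function of $Gf$ by $M_2f$, where $M_rf:=(M|f|^r)^{1/r}$. If $K_{r'}(E)<\infty$, then $M_2$ can be replaced by $M_r$, and the reverse H\"older inequality gives all $A_p$ weights. The resulting square function estimate also follows from Theorem \ref{Six}, but we include the short direct proof.

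The new ingredient is a way to build thick sets with all $K_q(E)$ finite. Branching increases the $\Lambda(q)$ constants. They can be reset by moving each point inside its own dyadic cell so as to destroy all short additive relations, and this does little harm at the intermediate scales. Alternating the two operations turns a set with exponent $\theta$ into a set with any exponent below $1/(2-\theta)$.

The same examples determine how bad the Littlewood--Paley constants can be. For the dyadic partition on the circle, J.~Bourgain \cite{Bo} showed that the norm of the square function on $L^p$ is of order $(p-1)^{-3/2}$ as $p\to1$. The growth is still polynomial for all iterated lacunary sets \cite{Six}. In general it is much faster, but it is not arbitrary.

\begin{thB}
$(i)$ For every Littlewood--Paley set $E$ there is $\alpha>0$ such that
$$\|S^E\|_{L^p\to L^p}\le\exp\big((p-1)^{-\alpha}\big)\qquad(1<p\le3/2).$$

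$(ii)$ For every $\alpha>0$ there is a Littlewood--Paley set $E\subset[0,1]$ such that $\|S^E\|_{L^p\to L^p}\ge\exp((p-1)^{-\alpha})$ for all $p$ close to $1$.
\end{thB}

Theorem A is proved in Section 2 and does not depend on Theorem B, which is proved in Section 3. Section 4 contains Theorem C, the counterpart of Theorem A for partitions of the integers.

\section{Proof of Theorem A}

The constant $\Lambda_q(X)$ increases with $X$ and with $q$. It is invariant under translations and integer dilations of $X$, and $\Lambda_q(X\cup Y)^2\le\Lambda_q(X)^2+\Lambda_q(Y)^2$. Testing $\sum_{a\in X}e(ax)$ on $|x|\le2^{-k}/6$ gives
\begin{equation}\label{dirichlet}
\Lambda_q(X)\ge\tfrac14(\#X)^{1/2}\,2^{-k/q}\qquad(X\subset\Z\cap[0,2^k)).
\end{equation}
We shall often use that $\fl{2^{-j}\fl{tE}}=\fl{2^{-j}tE}$ for integers $j\ge0$.

An \emph{$n$-cube} is a set
$$\{a+\epsilon_1d_1+\dots+\epsilon_nd_n:\epsilon_i\in\{0,1\}\},$$
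where $a\in\Z$ and the $d_i$ are positive integers, not necessarily distinct. A $0$-cube is a point. The next lemma is known in substance; see \cite{SS,HK89,Le,Six} and, for $(ii)$, \cite{FP}.

\begin{lemma}\label{nec}
Let $2<q<\infty$.

$(i)$ If $\|f\|_q\le B\|S^Ef\|_q$ for all Schwartz functions $f$, then $K_q(E)\le\sqrt2B$. In particular, $K_q(E)\le\sqrt2\,\|S^E\|_{L^{q'}\to L^{q'}}$.

$(ii)$ For every $K<\infty$ there is $n\ge2$ such that no set $X$ with $\Lambda_q(X)\le K$ contains an $n$-cube.
\end{lemma}

\begin{proof}
$(i)$ By dilation, it suffices to show that $\Lambda_q(X)\le B$ for every finite $X\subset\fl E$ whose elements have the same parity. Choose $\tau\in(1,2)$ with $(X+\tau)\cap E=\emptyset$. If $a<a'$ belong to $X$, then a point of $E\cap[a',a'+1)$ separates $a+\tau$ from $a'+\tau$.

Let $P=\sum_{a\in X}c_ae(a\,\cdot)$, let $\varphi\ne0$ be a Schwartz function with $\hat\varphi$ compactly supported, and put $f(x)=e(\tau x)\varphi(\eps x)P(x)$. For small $\eps$ we have $S^Ef(x)=|\varphi(\eps x)|\,\|c\|_2$. Also $\eps\|f\|_q^q\to\|\varphi\|_q^q\|P\|_q^q$ as $\eps\to0$. This proves the first claim. The second follows from $|\langle f,h\rangle|\le\|S^Ef\|_q\|S^Eh\|_{q'}$.

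$(ii)$ We may assume $q\le4$. Suppose that $X$ contains a cube of dimension $n=2^l-1$, with $d_1\le\dots\le d_n$. Put $D_s=\sum_{2^{s-1}\le i<2^s}d_i$ for $1\le s\le l$. Then $D_s>D_1+\dots+D_{s-1}$. So $F=\prod_s(1+e(D_s\,\cdot))$ is a sum of $2^l$ distinct characters from a translate of $X$. The Fourier coefficient of $|F|^2$ at each $D_s$ is at least $2^{l-1}$. Hence
$$l\,2^{l-1}\le\|F\|_q^2\,\Big\|\sum_se(D_s\,\cdot)\Big\|_{(q/2)'}\le K^22^l\,l^{2/q},$$
which bounds $l$.
\end{proof}

The upper bound comes from the pigeonhole argument of Szemer\'edi's cube lemma \cite{Sz}, applied at a well-chosen scale.

\begin{lemma}\label{density}
Let $n\ge2$ and $k\ge0$, and let $X\subset\Z$ be such that $\fl{2^{-k}X}$ is a single point. If none of the sets $\fl{2^{-j}X}$, $0\le j\le k$, contains an $n$-cube, then $\log_2\#X\le8k^{1-1/n}$.
\end{lemma}

\begin{proof}
Take a counterexample with the least $k$. Then $k\ge1$. Put $\theta=1-1/n$ and $R=k^{1/n}$. For $1\le j\le k$, minimality and concavity give
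\begin{equation}\label{growth}
\log_2\frac{\#X}{\#\fl{2^{-j}X}}\ge8\big(k^\theta-(k-j)^\theta\big)\ge\frac{4j}R .
\end{equation}
The case $j=1$ shows that $R\ge4$.

We construct sets $B_0=X$ and $B_i=B_{i-1}\cap(B_{i-1}-d_i)$, with $d_i\ge1$, such that
$$\#B_i\ge2^{1-R^i}\#X\qquad(0\le i\le n).$$
Suppose that $B=B_{i-1}$ has been found. Put $u=R^{i-1}$ and $j=\lceil Ru/4\rceil$, so that $1\le j\le R^i\le k$. By \eqref{growth}, $B$ meets at most $2^{-u}\#X\le\#B/2$ dyadic blocks of length $2^j$. So at least half of the points of $B$ are followed by another point of $B$ in the same block. Therefore some $d_i\in[1,2^j)$ satisfies
$$\#(B\cap(B-d_i))\ge2^{-j-1}\#B\ge2^{-j-u}\#X.$$
Since $j+u\le Ru/2+1\le Ru-1$, this is the required bound.

Any point of $B_n$ is the base of an $n$-cube in $X$, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem A$(i)$}]
By Lemma \ref{nec}, applied with $q=\max(p,p')$, there is $n\ge2$ such that no set $\fl{2^kE}$ contains an $n$-cube. Cover $I$ by two half-open dyadic intervals $J$ of length $2^l\in(|I|,2|I|]$, and put $k=\lceil\log_2(2^l/\delta)\rceil$. Lemma \ref{density} for $X=\fl{2^{k-l}(E\cap J)}$ gives
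$$N(E\cap J,\delta)\le\#X\le2^{8k^{1-1/n}}.$$
Hence any $\theta\in(1-1/n,1)$ will do.
\end{proof}

We turn to the construction. For even $q$ and $z\in\Z^q$ write
$$\sigma(z):=z_1+\dots+z_{q/2}-z_{q/2+1}-\dots-z_q.$$
If $u_1,\dots,u_q$ are nonnegative, finitely supported functions on $X$, then
\begin{equation}\label{count}
\sum_{z\in X^q,\ |\sigma(z)|<q/2}\ \prod_{i=1}^qu_i(z_i)\le q\,\Lambda_q(X)^q\prod_{i=1}^q\|u_i\|_2 .
\end{equation}
Indeed, each value of $\sigma(z)$ contributes one Fourier coefficient of a product of $q$ trigonometric polynomials, and H\"older's inequality applies.

The second part of the next lemma is the usual greedy construction of a $B_h$ set, combined with an observation of Rudin \cite{Ru}.

\begin{lemma}\label{lift}
Let $X\subset\Z$ be finite and let $Q$ be a positive integer.

$(i)$ If $q$ is even and $Y_a\subset\{0,\dots,Q-1\}$ for $a\in X$, then
$$\Lambda_q(\{Qa+b:a\in X,\ b\in Y_a\})\le2\Lambda_q(X)\max_a\Lambda_q(Y_a).$$

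$(ii)$ If $h\ge1$ is an integer and $Q\ge(2\#X)^{2h}$, then there are $b_a\in\{0,\dots,Q-1\}$ such that $\Lambda_q(\{Qa+b_a:a\in X\})\le\sqrt q$ for all even $q\le2h$.
\end{lemma}

\begin{proof}
$(i)$ Let $f=\sum_ae(Qa\,\cdot)f_a$, where $f_a$ has spectrum in $Y_a$, and expand $|f|^q$. The term indexed by $z\in X^q$ has integral zero unless $|\sigma(z)|<q/2$. Its integral is always at most $\prod_i\|f_{z_i}\|_q$ in modulus. Now apply \eqref{count} with $u_i(a)=\|f_a\|_q$, and use $q^{1/q}\le2$.

$(ii)$ Choose the points $Qa+b_a$ one at a time, so that a sum of $h$ chosen points determines its terms up to order. A new point $x$ has only to avoid the equations
$$sx+y_1+\dots+y_{h-s}=y'_1+\dots+y'_h\qquad(1\le s\le h),$$
in which $y_i,y_i'$ are earlier points. These exclude at most $h(\#X)^{2h-1}<Q$ values. For the resulting set and $h'\le h$, Parseval's identity for $f^{h'}$ gives $\|f\|_{2h'}^{2h'}\le h'!\,\|f\|_2^{2h'}$.
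\end{proof}

A \emph{tree} is a sequence of sets $X_k\subset\Z\cap[0,2^k)$, $k\ge0$, with $X_0=\{0\}$ and $\fl{X_{k+1}/2}=X_k$. We require that, for each $k$, all points of $X_k$ have the same number (one or two) of preimages in $X_{k+1}$. Thus $\log_2\#X_k$ is an integer not exceeding $k$. We call $\theta\in[0,1)$ \emph{attainable} if there are a tree and $c>0$ such that
\begin{equation}\label{attain}
\log_2\#X_k\ge ck^\theta\quad(k\ge1),\qquad\sup_k\Lambda_q(X_k)<\infty\quad\text{for every even }q.
\end{equation}

\begin{lemma}\label{trees}
Every $\theta\in[0,1)$ is attainable.
\end{lemma}

\begin{proof}
The tree with $X_k=\{0,2^{k-1}\}$ for $k\ge1$ shows that $0$ is attainable. We prove that if $\theta$ is attainable, then so is $1/(2-\theta+\eta)$ for every $\eta>0$. The supremum $\theta_*$ of the attainable exponents then satisfies $\theta_*\ge1/(2-\theta_*)$, which forces $\theta_*=1$.

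Let $(Y_k)$ be a tree satisfying \eqref{attain} with exponent $\theta$. We build a new tree $(X_k)$ in stages, starting from $k_0=0$. Suppose that it is defined up to level $k_{j-1}$, and put $L_{j-1}=1+\log_2\#X_{k_{j-1}}$. Stage $j$ has two parts.

First we attach a copy of the old tree to every point:
$$X_{k_{j-1}+l}:=2^lX_{k_{j-1}}+Y_l\qquad(1\le l\le L_{j-1}).$$
Call the last of these sets $Z$. Put $L_j=1+\log_2\#Z$, $h_j=\lceil L_j^\eta\rceil$ and $t_j=2h_jL_j$.

Next we apply Lemma \ref{lift}$(ii)$ to $Z$, with $h=h_j$ and $Q=2^{t_j}$. We continue the tree without branching by
$$X_{k_{j-1}+L_{j-1}+l}:=\{2^la+\fl{2^{l-t_j}b_a}:a\in Z\}\qquad(1\le l\le t_j).$$
The stage ends at level $k_j=k_{j-1}+L_{j-1}+t_j$.

Since $L_j-L_{j-1}=\log_2\#Y_{L_{j-1}}$, we have
$$L_{j-1}+cL_{j-1}^\theta\le L_j\le2L_{j-1}.$$
In particular $L_j\to\infty$ and $h_j\to\infty$.

Fix an even $q$ and let $B=\sup_k\Lambda_q(Y_k)$. We have $\Lambda_q(X_{k_j})\le\sqrt q$ as soon as $2h_j\ge q$. Hence $B':=\sup_j\Lambda_q(X_{k_j})$ is finite. By Lemma \ref{lift}$(i)$, $\Lambda_q(X_k)\le2BB'$ in the first part of every stage. A second application, now with singletons in place of the sets $Y_a$, gives $\Lambda_q(X_k)\le4BB'$ in the second part.

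It remains to count. We have
$$k_j\le5h_j\sum_{i\le j}L_{i-1}\le5h_jL_j^{1-\theta}\sum_{i\le j}L_{i-1}^\theta\le\frac{10}c\,L_j^{2-\theta+\eta}.$$
If $k_{j-1}<k\le k_j$, then $\#X_k\ge2$ and so $2\log_2\#X_k\ge L_{j-1}\ge L_j/2$. Therefore $\log_2\#X_k\ge c'k^{1/(2-\theta+\eta)}$.
\end{proof}

The last ingredient is the passage to weighted estimates. Its second step is a Calder\'on--Zygmund decomposition for many frequencies, in the spirit of \cite{NOT} and \cite{Six}. The standard facts on weights can be found in \cite{Duo,GR}.

\begin{proposition}\label{weighted}
Let $E$ be a nonempty closed null set with $K_q(E)<\infty$ for all $q<\infty$. Then $E$ has properties {\rm(a)} and {\rm(b)} of Theorem A. Moreover, with an absolute constant $C$,
\begin{equation}\label{quant}
\|S^E\|_{L^p\to L^p}\le C^{p'}K_{2p'}(E)^4\qquad(1<p\le3/2).
\end{equation}
\end{proposition}

\begin{proof}
Let $r\in(1,3/2]$ or $r=2$, and put $K=K_{r'}(E)\ge1$. Note that $K=1$ if $r=2$. The functions $f$ below are bounded and compactly supported.

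\emph{Step 1: one scale.} Let $\Gamma_k=\fl{2^{-k}E}+\{-9,\dots,9\}$, so that $\Lambda_{r'}(\Gamma_k)\le5K$. For a Schwartz function $\varphi$ put $\varphi_{k,n}(x)=2^k\varphi(2^kx)e(2^knx)$. Its Fourier transform is $\hat\varphi(2^{-k}\xi-n)$. Also put
$$\cA_kf(x)=\Big(\int\frac{2^k|f(y)|^r}{(1+2^k|x-y|)^4}\,dy\Big)^{1/r}.$$
We claim that
\begin{equation}\label{single}
\Big(\sum_{n\in\Gamma_k}|\varphi_{k,n}*f|^2\Big)^{1/2}\le C_\varphi K\cA_kf .
\end{equation}
Indeed, for $P=\sum_{n\in\Gamma_k}c_ne(n\,\cdot)$ we have
$$\sum_nc_n\varphi_{k,n}*f(x)=\int\varphi(u)P(u)f(x-2^{-k}u)\,du.$$
H\"older's inequality for the measure $(1+|u|)^{-4}du$, the periodicity of $P$ and duality in $\ell^2$ give \eqref{single}.

Let $\cW$ be the family of maximal dyadic intervals $\omega$ with $\dist(\omega,E)\ge2|\omega|$. It is a partition of $\R\setminus E$, and $\dist(\omega,E)<5|\omega|$ for $\omega\in\cW$. Fix a Schwartz function $\phi$ with $\hat\phi=1$ on $[0,1]$ and $\hat\phi$ supported in $(-1,2)$. For $\omega=2^k[n,n+1)\in\cW$ put $\phi_\omega=\phi_{k,n}$. Then $n\in\Gamma_k$, and
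\begin{equation}\label{supp}
|\omega|\le\dist(\xi,E)\le7|\omega|\qquad\text{on the support of }\hat\phi_\omega.
\end{equation}
Define
$$G_kf=\Big(\sum_{|\omega|=2^k}|\phi_\omega*f|^2\Big)^{1/2},\qquad Gf=\Big(\sum_k(G_kf)^2\Big)^{1/2}.$$
By \eqref{supp} the supports have bounded overlap, so $G$ is bounded on $L^2$.

\emph{Step 2: weak type.} For $r\le3/2$ we show that
\begin{equation}\label{weak}
|\{Gf>\lambda\}|\le CK^4\lambda^{-r}\|f\|_r^r .
\end{equation}
Take a Schwartz function $\psi$ with $\hat\psi$ supported in $[-1,1]$ and $\sum_{n\in\Z}\hat\psi(\cdot-n)=1$. Put $P_kf=\sum_{n\in\Gamma_k}\psi_{k,n}*f$. The symbol of $P_k$ equals $1$ where $\dist(\xi,E)\le7\cdot2^k$, and it vanishes where $\dist(\xi,E)>11\cdot2^k$.

Let $\omega=2^l[n,n+1)\in\cW$. By \eqref{supp}, $\phi_\omega*P_kf$ equals $\phi_\omega*f$ if $l\le k$, and equals $0$ if $l\ge k+4$. In the three remaining cases it is a sum of some of the functions $\varphi_{l,n}*f$ with $\hat\varphi(\xi)=\hat\phi(\xi)\hat\psi(2^{l-k}\xi+u)$, $u\in\Z$, $|u|\le17$. So \eqref{single} gives
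\begin{equation}\label{bad}
G(f-P_kf)\le CK\sum_{l>k}\cA_lf .
\end{equation}

Let $J$ run over the maximal dyadic intervals on which the mean of $|f|^r$ exceeds $\lambda^r$, and let $\Omega$ be their union. Then $|\Omega|\le\lambda^{-r}\|f\|_r^r$. For $|J|=2^{-k}$ put
$$f_J=f\chi_J,\qquad g_J=P_kf_J,\qquad v_J(x)=(1+\dist(x,J)/|J|)^{-2}.$$
Since $\int|f_J|^r\le2\lambda^r|J|$, we have $\cA_kf_J\le C\lambda v_J$ everywhere. For $l>k$ we have $\cA_lf_J\le C2^{k-l}\lambda v_J$ outside $3J$. Hence, by \eqref{bad},
\begin{equation}\label{bad2}
\sum_J\int_{\R\setminus3J}G(f_J-g_J)\le CK\lambda|\Omega|.
\end{equation}

Let $\tilde\psi$ be a Schwartz function whose Fourier transform is $1$ on $[-1,1]$. For $h\in L^2$, two applications of \eqref{single} give
$$|\langle g_J,h\rangle|=\Big|\sum_{n\in\Gamma_k}\langle\psi_{k,n}*f_J,\tilde\psi_{k,n}*h\rangle\Big|\le CK^2\lambda\int v_JM_rh\le CK^2\lambda\int_JM(M_rh).$$
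The operator $MM_r$ is bounded on $L^2$, uniformly for $r\le3/2$. So $\sum_Jg_J$ converges in $L^2$, and its norm is at most $CK^2\lambda|\Omega|^{1/2}$. Also $\|f\chi_{\R\setminus\Omega}\|_2^2\le\lambda^{2-r}\|f\|_r^r$. The $L^2$ bound for $G$ and \eqref{bad2} now give \eqref{weak}.

\emph{Step 3: the sharp maximal function.} Restrict the sums defining $G$ to a finite part of $\cW$. The estimates will not depend on this part. We show that
\begin{equation}\label{sharp}
M^\sharp(Gf)\le C_{r,K}M_rf,
\end{equation}
with an absolute constant when $r=2$.

Let $Q$ be an interval and $x_0\in Q$. The mean of $G(f\chi_{3Q})$ over $Q$ is at most $C_{r,K}M_rf(x_0)$. This follows from \eqref{weak} and Kolmogorov's inequality, or from the $L^2$ bound if $r=2$.

Put $f_2=f\chi_{\R\setminus3Q}$. If $2^k|Q|>1$, then \eqref{single} gives
$$G_kf_2\le CK(2^k|Q|)^{-3/r}M_rf(x_0)\qquad\text{on }Q.$$
If $2^k|Q|\le1$, note that $G_kf_2(x)$ is the $\ell^2$ norm of the vector with entries $e(-2^knx)\,\phi_{k,n}*f_2(x)$. Its derivative has entries $2^ke(-2^knx)\,(\phi')_{k,n}*f_2(x)$. By \eqref{single}, the oscillation of $G_kf_2$ on $Q$ is at most $CK2^k|Q|M_rf(x_0)$. Summing over $k$ bounds the oscillation of $Gf_2$ on $Q$ by $CKM_rf(x_0)$. This proves \eqref{sharp}.

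\emph{Step 4: conclusion.} Let $w\in A_p$. By the reverse H\"older inequality, $w\in A_{p/r}$ for some $r\in(1,3/2]$ with $r<p$. The truncated $Gf$ is bounded by a multiple of $Mf$, so the weighted Fefferman--Stein inequality applies to it. With \eqref{sharp} and monotone convergence, this shows that $G$ is bounded on $L^p(w)$.

Let $|m|\le1$, and let $m$ take a constant value $m_\omega$ on each $\omega\in\cW$. Then
$$\langle T_mf,h\rangle=\sum_\omega m_\omega\langle S_\omega(\phi_\omega*f),\phi_\omega*h\rangle.$$
The $\ell^2$-valued estimate for the Hilbert transform on $L^p(w)$ yields
\begin{equation}\label{dual}
|\langle T_mf,h\rangle|\le C_{p,w}\|Gf\|_{p,w}\|Gh\|_{p',w^{1-p'}} .
\end{equation}
This applies to $m=\sum_{I\in\cI_E}\pm\chi_I$. Khintchine's inequality gives the upper estimate in (a), and the lower one follows by duality.

To get \eqref{quant}, take $w=1$, so that $C_{p,w}\le Cp'$ in \eqref{dual}. Interpolating \eqref{weak}, for $r=(1+p)/2$, with the $L^2$ bound gives $\|G\|_{L^p\to L^p}\le Cp'K_{2p'}(E)^4$. The good-$\lambda$ proof of the Fefferman--Stein inequality on $L^{p'}$ has constant at most $C^{p'}$. So \eqref{sharp} with $r=2$ gives $\|G\|_{L^{p'}\to L^{p'}}\le C^{p'}$, and \eqref{quant} follows.

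For (b), let $m\in V_s(E)$ and $w\in A_{2/s}$. The functions $m\chi_I$, $I\in\cI_E$, form a bounded subset of $V_s(D)$. By Theorem \ref{Krol} and the closed graph theorem, they are uniformly bounded multipliers on $L^2(w)$. Hence, by (a),
$$\|T_mf\|_{2,w}^2\le C\sum_I\|T_{m\chi_I}S_If\|_{2,w}^2\le C\sum_I\|S_If\|_{2,w}^2\le C\|f\|_{2,w}^2 .$$
As in \cite[Section 2]{Kr}, Rubio de Francia's extrapolation theorem \cite[Theorem 3]{RdF84} passes from $L^2(w)$, $w\in A_{2/s}$, to $L^p(w)$, $p>s$, $w\in A_{p/s}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem A$(ii)$}]
By Lemma \ref{trees}, there is a tree satisfying \eqref{attain} with some exponent $\theta_1\in(\theta,1)$. Put
$$E=\bigcap_{k\ge0}\bigcup_{a\in X_k}2^{-k}[a,a+1].$$
By \eqref{dirichlet} with $q=4$ we have $\#X_k\le C2^{k/2}$, so $E$ is a compact null set. Moreover, $\fl{2^kE}\subset X_k\cup(X_k+1)$ for $k\ge0$, and $\fl{2^kE}=\{0\}$ for $k<0$. Hence all $K_q(E)$ are finite, and Proposition \ref{weighted} gives (a) and (b).

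Each infinite branch of the tree determines a point of $E$. Let $\nu$ be the image of the uniform probability measure on the branches. An interval $J$ of length at most $2^{-k}$ meets at most three of the intervals $2^{-k}[a,a+1]$. Therefore
$$\nu(J)\le3/\#X_k\le3\cdot2^{-ck^{\theta_1}},$$
which gives (c). The measure $\nu$ has no atoms and its support is $E$, so $E$ is perfect.
\end{proof}

\section{Proof of Theorem B}

Part $(ii)$ will follow quickly from Theorem A. For part $(i)$ we need a bound on the growth of $K_q(E)$ in $q$, and we obtain it by iterating the next lemma. For an integer, a vector or a set $a$, we abbreviate $a^{(j)}:=\fl{2^{-j}a}$.

\begin{lemma}\label{step}
There is an absolute constant $c_0\ge1$ with the following property. Let $q\ge6$ be even, $0<\eps\le1/2$, $\eta=\eps^{c_0q^4}$ and $K\ge1/\eta$. Let $Y\subset\Z$ be a finite set with
$$\Lambda_q(Y^{(j)})\le K\quad(j\ge0),\qquad\Lambda_q(Y\cap(Y-d))\le\eta K\quad(d\ge1).$$
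Then $\Lambda_q(Y)\le\eps K$.
\end{lemma}

\begin{proof}
Since $q$ is even, it suffices to estimate $f=\sum_{a\in Y}c_ae(a\,\cdot)$ with $c_a\ge0$ and $\sum c_a^2=1$. For $t>0$ and $\bt\in(0,\infty)^q$ put
$$Y(t)=\{a:c_a>t\},\qquad\cR(\bt)=\Big\{\rho\in\prod_iY(t_i):\sigma(\rho)=0\Big\}.$$
We call the elements of $\cR(\bt)$ \emph{relations}. The \emph{weight} of a family of relations is the integral of its cardinality with respect to $\bt$. The weight of all relations is $\|f\|_q^q$.

For a family of sets $Z(t)\subset Y^{(j)}$ put $\|Z\|^2=\int_0^\infty2t\,\#Z(t)\,dt$. Thus the family $Y(t)^{(j)}$ has norm at most $1$. A subset of $(0,\infty)$ of measure $\zeta$ has $2t\,dt$-measure at least $\zeta^2$. So the function $z\mapsto|\{t:z\in Z(t)\}|$ has $\ell^2$ norm at most $\|Z\|$, and \eqref{count} gives
\begin{equation}\label{count2}
\int\#\Big\{z\in\prod_iZ_i(t_i):|\sigma(z)|<q/2\Big\}\,d\bt\le qK^q\prod_i\|Z_i\|.
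\end{equation}
Note that $|\sigma(\rho^{(j)})|<q/2$ for every relation $\rho$ and every $j\ge0$.

Let $m\ge3$ be an integer, to be chosen later, and put $L=m^4$, $H=L^{4q}$. Rank the elements of each $Y(t)$ in increasing order. Two relations in $\cR(\bt)$ are \emph{close} if their ranks differ by at most $H$ in every coordinate. A relation is \emph{flexible} if it is close to a different relation with which it shares at least one coordinate. Otherwise it is \emph{rigid}.

\emph{Step 1: flexible relations.} For $s\in\Z$ and $a\in Y(t)$, let $a+d_{s,t}(a)$ be the element of $Y(t)$ whose rank exceeds that of $a$ by $s$. Omitting the terms for which there is no such element, put
$$g_s(x,y)=\int_0^\infty\sum_{a\in Y(t)}e(ax+d_{s,t}(a)y)\,dt=\sum_{a,d}c_{a,d}\,e(ax+dy).$$
Here $c_{a,d}\ge0$ and $\sum_dc_{a,d}\le c_a$. Hence $\|g_s\|_{L^q(\T^2)}\le\|f\|_q\le K$. Also $g_0(x,y)=f(x)$.

If $s\ne0$ and $c_{a,d}\neq0$, then $d\ne0$ and $a\in Y\cap(Y-d)$. The latter set is a translate of $Y\cap(Y-|d|)$. Parseval's identity in $y$ and the triangle inequality in $L^{q/2}$ give
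$$\|g_s\|_{L^q_x(L^2_y)}^2\le\eta^2K^2\sum_{a,d}c_{a,d}^2\le\eta^2K^2.$$
Interpolating between the two bounds, we get
$$\|g_s\|_{L^q_x(L^{q/2}_y)}\le\eta^{2/(q-2)}K\qquad(s\ne0).$$

The relations which remain relations after the ranks are shifted by $(s_1,\dots,s_q)$ have weight
$$\iint\prod_{i\le q/2}g_{s_i}\prod_{i>q/2}\overline{g_{s_i}}\,dx\,dy.$$
For a flexible relation we may take all $|s_i|\le H$, with one shift zero and another nonzero. Apply H\"older's inequality in $y$ with exponents $\infty,q/2,q,\dots,q$, and then in $x$. It follows that the flexible relations have weight at most
\begin{equation}\label{flex}
(3H)^q\eta^{2/q}K^q.
\end{equation}

\emph{Step 2: the scale of a rigid relation.} Let $\cF(\bt)$ be the set of rigid relations. It is empty unless $\bt\in(0,1)^q$. So the $\bt$ with $\#\cF(\bt)<m$ contribute weight at most $m$, and we discard them.

For $\rho\in\cF(\bt)$ let $j=j(\rho)\ge0$ be the least integer such that at least $m$ members of $\cF(\bt)$ lie within $\ell^\infty$-distance $2^j$ of $\rho$. We have $j\le j_*$, where $j_*\ge0$ is a fixed integer with $2^{j_*}\ge\operatorname{diam}Y$. Splitting a dyadic cube into its $2^q$ children shows that at most $2^qm$ members of $\cF(\bt)$ have given values of $j(\rho)=j$ and $\rho^{(j)}$.

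By minimality, there is a relation $\rho'$ with $2^{j-1}<\|\rho'-\rho\|_\infty\le2^j$. Since $\sigma(\rho'-\rho)=0$, at least two indices $i$ satisfy $\rho_i^{(j)}\in B_j(t_i)$, where
$$B_j(t)=\{a^{(j)}:\ a\in Y(t),\ \ 2^{j-1}/q\le|a-a'|\le2^j\text{ for some }a'\in Y(t)\}.$$
At the cost of a factor $q^2$, we consider only the relations for which these indices are $1$ and $2$. The signs in $\sigma$ will play no role.

We claim that
\begin{equation}\label{pack}
\sum_{j\ge0}\|B_j\|^2\le Cq.
\end{equation}
Fix $t$, and let $P(r)$ be the largest size of a subset of $Y(t)$ with mutual distances at least $r$. Take such a subset $S$ for $r=2^{j+2}$. For each $z\in B_j(t)$, one of the two corresponding points $a,a'$ is at distance at least $2^{j-2}/q$ from $S$. These points are more than $2^j$ apart when $z$ runs through a residue class modulo $4$. Hence
$$\#B_j(t)\le4\big(P(2^{j-2}/q)-P(2^{j+2})\big).$$
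The sum over $j$ telescopes and is at most $4(5+\log_2q)\#Y(t)$. This proves \eqref{pack}.

Combining these facts with \eqref{count2}, we obtain the following principle.
\begin{itemize}
\item[$(*)$] Suppose that the families $Z_{i,j}(t)\subset Y^{(j)}$ satisfy $\prod_{i\ge3}\|Z_{i,j}\|\le\gamma$ for all $j$. Then the relations under consideration with $\rho_i^{(j)}\in Z_{i,j}(t_i)$ for $j=j(\rho)$ and all $i\ge3$ have weight at most $C^qm\gamma K^q$.
\end{itemize}

\emph{Step 3: crowded coordinates.} Put
$$n_j(a,t)=\#\{a'\in Y(t):|a'-a|\le2^j\},\qquad N_i=n_{j(\rho)}(\rho_i,t_i).$$
The family $\{a^{(j)}:a\in Y(t),\ n_j(a,t)\ge u\}$ has norm at most $(3/u)^{1/2}$. Consider the relations with $N_i\ge m$ for all $i\ge3$, and those with $N_i\ge L$ for some $i\ge3$. Since $q\ge6$, principle $(*)$ applies to both with $\gamma\le9m^{-2}$. Their weight is at most $C^qK^q/m$.

For every remaining relation, $N_i<L$ for all $i\ge3$, and $N_{i_0}<m$ for some $i_0\ge3$. So two of the $m$ rigid relations near $\rho$ share the coordinate $i_0$. Being rigid, they are not close. Thus $N_i>H$ for some $i$, and necessarily
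\begin{equation}\label{large}
\max(N_1,N_2)>H.
\end{equation}

Let $s(a,t)$ be the least $j\in[0,j_*]$ with $n_j(a,t)\ge L$, and put $s(a,t)=j_*+1$ if there is none. The remaining relations satisfy $s(\rho_i,t_i)>j(\rho)$ for all $i\ge3$.

Let $\mu$ be the probability measure on $\{(a,t):a\in Y(t)\}$ given by counting measure times $2t\,dt$. For $1\le l\le L$ let $s_l$ be the least integer with $\mu(s\le s_l)\ge l/L$. Then $s_L=\max s$. For $j<s_L$ let $j^+$ be the least of the $s_l$ exceeding $j$. By construction,
$$\mu(j<s<j^+)\le1/L.$$
So the family $\{a^{(j)}:a\in Y(t),\ j<s(a,t)<j^+\}$ has norm at most $m^{-2}$. By $(*)$, the remaining relations with $s(\rho_i,t_i)<j(\rho)^+$ for some $i\ge3$ have weight at most $C^qK^q/m$.

\emph{Step 4: the last relations.} For the relations still left, put $k=j(\rho)^+-1\ge j(\rho)$. This number takes at most $L$ values, and we fix one of them. We have $n_k(\rho_i,t_i)<L$ for $i\ge3$. So, given $z=\rho^{(k)}$, there are at most $L^{q-2}$ choices of $(\rho_3,\dots,\rho_q)$.

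Put $w(z,t)=\#\{a\in Y(t):|a^{(k)}-z|\le1\}$ for integers $z$. Let $w_-\le w_+$ be the two numbers $w(z_1,t_1)$ and $w(z_2,t_2)$. By \eqref{large}, $w_+>H$.

Once $z$ and $\rho_3,\dots,\rho_q$ are fixed, $\rho_2$ is a strictly monotone function of $\rho_1$. So there are at most $w_-$ such relations. List them by increasing $\rho_1$. By rigidity, between two consecutive ones the rank of $\rho_1$ or of $\rho_2$ changes by more than $H$. So their number is also at most $1+2w_+/H\le3w_+/H$. It is therefore at most $w_-^{3/4}(3w_+/H)^{1/4}$.

For $u\ge0$ let $W_u(t)=\{z\in Y(t)^{(k)}:2^u\le w(z,t)<2^{u+1}\}$. Then $\sum_u2^u\|W_u\|^2\le3$. By \eqref{count2}, the last relations have total weight at most
$$CL^{q-1}H^{-1/4}qK^q\sum_{u,v}2^{-|u-v|/4}\,2^{u/2}\|W_u\|\,2^{v/2}\|W_v\|\le\frac{Cq}LK^q.$$

Adding \eqref{flex} and all the other contributions, we find an absolute constant $C_1\ge1$ such that
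$$\|f\|_q^q\le\frac{C_1^q}mK^q+(3H)^q\eta^{2/q}K^q+m.$$
Take $m=\lceil3(C_1/\eps)^q\rceil$. Then $m\le\eps^{-Cq}$ and $(3H)^q\le\eps^{-Cq^3}$. Since $\eta^{2/q}=\eps^{2c_0q^3}$ and $K\ge1/\eta$, each of the three terms is at most $\eps^qK^q/3$ if $c_0$ is large enough.
\end{proof}

\begin{proof}[{\bf Proof of Theorem B}]
$(i)$ By Lemma \ref{nec}, there is $n$ such that no set $\fl{2^kE}$ contains an $n$-cube. We claim that, for even $q\ge6$,
\begin{equation}\label{Kq}
\log_2K_q(E)\le(c_0q^4)^n.
\end{equation}
Let $X$ be a finite subset of some $\fl{2^kE}$. Put $K=\max_{j\ge0}\Lambda_q(X^{(j)})$, which is finite, and $\eps_i=2^{-(c_0q^4)^{n-i}}$ for $0\le i\le n$. Suppose that $K\ge1/\eps_0$.

We show by induction on $i$ that every set $Y\subset X^{(j)}$, $j\ge0$, without $i$-cubes satisfies $\Lambda_q(Y)\le\eps_iK$. For $i=0$ the set $Y$ is empty. If $Y$ has no $i$-cube, then $Y\cap(Y-d)$ has no $(i-1)$-cube for any $d\ge1$. So Lemma \ref{step} applies with $\eps=\eps_i$ and $\eta=\eps_{i-1}$, and completes the induction.

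For $i=n$ we get $K\le K/2$, which is absurd. This proves \eqref{Kq}. By \eqref{quant}, $\log\|S^E\|_{L^p\to L^p}\le C(p-1)^{-4n}$ for $1<p\le3/2$. The constant is absorbed by increasing the exponent.

$(ii)$ Choose $\theta<1$ with $\theta/(1-\theta)>\alpha$, and let $E$ be the set from Theorem A$(ii)$. Put $q=p'$. For $k\ge0$ we have $\fl{2^kE}\subset[0,2^{k+1})$ and $\#\fl{2^kE}\ge N(E,2^{-k})$. Lemma \ref{nec}$(i)$ and \eqref{dirichlet} give
$$\log\|S^E\|_{L^p\to L^p}\ge\tfrac12x^\theta-x/q-C\qquad(x=k\log2).$$
Take the largest $k$ with $x\le(q/4)^{1/(1-\theta)}$. For large $q$, the right-hand side is then at least $cq^{\theta/(1-\theta)}$, which exceeds $(p-1)^{-\alpha}$.
\end{proof}

\begin{remark}
Iterated lacunary sets satisfy weak type estimates of the form
$$|\{S^Ef>\lambda\}|\le C\int\frac{|f|}\lambda\log^s\Big(e+\frac{|f|}\lambda\Big);$$
see \cite{TW,Six}. Splitting $f$ at height $\lambda$ and using the $L^2$ bound, one deduces from such an estimate that $\|S^E\|_{L^p\to L^p}=O((p-1)^{-s-1})$. So for the sets of Theorem B$(ii)$ it fails for every $s$.
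\end{remark}

\section{Discrete analogue of Theorem A}

Let $0=a_0<a_1<\dots$ be integers. Partition $\Z$ into the negative integers and the blocks $[a_j,a_{j+1})$, and let $S^a$ be the corresponding square function on $\T$.

On the line, the last remark of \cite[Section 3]{Kr} shows that a partition whose lengths grow regularly and subexponentially has a square function which is unbounded on every $L^p$ with $p<2$. Without regularity, the endpoints can grow almost polynomially.

\begin{thC}
$(i)$ If $\|S^af\|_p\simeq\|f\|_p$ for some $p\in(1,\infty)$, $p\ne2$, then there is $\eps>0$ such that $a_j\ge\exp(\log^{1+\eps}j)$ for all large $j$.

$(ii)$ For every $\eps>0$ there is a sequence with $a_j\le\exp(\log^{1+\eps}j)$ for all large $j$, such that $\|S^af\|_p\simeq\|f\|_p$ for every $p\in(1,\infty)$.
\end{thC}

\begin{proof}[{\bf Proof of Theorem C}]
$(i)$ Put $F=\{a_j:j\ge0\}$ and $q=\max(p,p')$. Then $\|f\|_q\le B\|S^af\|_q$ for some $B$. Let $k\ge0$, and let $X\subset\fl{2^{-k}F}$ be finite, with elements of the same parity. The integers $2^k(x+1)$, $x\in X$, lie in distinct blocks. Hence $\Lambda_q(X)\le B$.

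By Lemma \ref{nec}$(ii)$, there is $n\ge2$ such that no $\fl{2^{-k}F}$ contains an $n$-cube. If $2^{k-1}\le a_j<2^k$, then Lemma \ref{density} for $F\cap[0,2^k)$ gives $\log_2j\le8k^{1-1/n}$. So any $\eps<1/(n-1)$ will do.

$(ii)$ Take a tree satisfying \eqref{attain} with $\theta>1/(1+\eps)$. Let $(a_j)$ enumerate the set
$$F=\{0\}\cup\bigcup_{k\ge0}(2^k+X_k).$$
We have $a_j<2^{k+1}$ whenever $j\le\#X_k$. Hence $\log a_j\le C(\log j)^{1/\theta}$ for $j\ge2$.

The classical Littlewood--Paley inequality and the triangle inequality in $L^{q/2}$ give $\Lambda_q(F)\le C_q\sup_k\Lambda_q(X_k)<\infty$. For $l\ge0$ we have $\fl{2^{-l}F}\subset F$, while $\fl{2^lF}$ is a dilate of $F$. So all $K_q(F)$ are finite.

By \eqref{dual}, the symbols $m=\sum_{I\in\cI_F}\pm\chi_I$ are uniformly bounded multipliers on $L^p(\R)$. The function $m(\cdot+1/2)$ is continuous at the integers, and its restriction to $\Z$ is an arbitrary choice of signs on the sets of the partition. By de Leeuw's theorem \cite{dL}, these restrictions are uniformly bounded multipliers on $L^p(\T)$. Khintchine's inequality and duality complete the proof.
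\end{proof}

\end{document}
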